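\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\bd}{\partial}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sd}{\mathcal{S}^\dagger}
\newcommand{\Td}{\mathcal{T}^\dagger}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Sequentially disjoint surfaces and distortion]{Sequentially disjoint surfaces and distortion in homeomorphism groups of $3$-manifolds}
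\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a closed manifold~$M$, the fragmentation norm gives the group $\Homeo_0(M)$ a canonical quasi-isometry type. On orientable surfaces, Militon showed that this norm is comparable to displacement in the universal cover. We prove that his theorem fails for every closed $3$-manifold with infinite fundamental group. Each of them carries a smooth flow whose orbits are fixed points and contractible circles of bounded length, and whose time-one map is undistorted.

The obstruction comes from knotting, and we detect it in the complex of hypersurfaces of Herrmann and Quintanilha. Twisting $k$~times along a suitable knot moves a surface a bounded distance in that complex, but about $k$~steps or more are needed once the genus of the intermediate surfaces is bounded.

In the opposite direction, we prove that $\Homeo_0(L)$ is bounded, and even strongly distorted, for every lens space~$L$. The two results decide the $3$-dimensional version of Militon's theorem except when the fundamental group is finite and not cyclic.
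\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fragmentation and displacement}

Let $M$ be a closed connected manifold with a fixed finite cover by open balls. Every element~$g$ of the identity component $\Homeo_0(M)$ is a product of homeomorphisms supported in these balls \cite{EK71}, and the least number of factors is its \textbf{fragmentation norm}~$\|g\|$. Mann and Rosendal proved that, up to quasi-isometry, this norm depends only on the topological group \cite{MR18}. We call $g$ \textbf{undistorted} if $\|g^k\|$ grows linearly in~$k$. It is then undistorted in every finitely generated subgroup containing it.

The standard lower bound for~$\|g\|$ is the \textbf{displacement} of~$g$. This is the diameter of $\tilde g(D)$, where $\tilde g$ is a lift to the universal cover and $D$ is a compact fundamental domain. Militon showed that on closed orientable surfaces there is no other obstruction: the norm and the displacement bound each other linearly \cite{Mi14}. Our first main theorem says that in dimension~$3$ this is false whenever displacement is an unbounded function.

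Let $N \cong \RR/\ZZ \times \DD^2$ be a solid torus in a $3$-manifold~$M$. A continuous function $u\colon \DD^2 \to \RR$ vanishing on $\bd\DD^2$ defines the \textbf{twist} $f_u \in \Homeo_0(M)$, which is the identity outside~$N$ and is given on~$N$ by
\[ f_u(t,z) = (t + u(z), z). \]

\begin{thm}[Undistorted twists without displacement]\label{thm:main}
Let $M$ be a closed connected $3$-manifold with infinite fundamental group. Then there are a smooth null-homotopic solid torus $N \subset M$ and a constant $C \geq 1$ such that, for all~$u$,
\[ C^{-1}\|u\|_\infty - C \;\le\; \|f_u\| \;\le\; C\|u\|_\infty + C. \]
\end{thm}

Since $N$ lifts to the universal cover, the displacements of all the~$f_u$ have a common bound. For smooth $u \neq 0$ supported in the interior of~$\DD^2$, the flow $s \mapsto f_{su}$ is the one announced in the abstract. Letting $u$ vary, we see that every separable metric space embeds quasi-isometrically in a subset of $\Homeo_0(M)$ on which displacement is bounded. In the $3$-torus, one can take for~$N$ a neighborhood of a Whitehead double of a coordinate circle.

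When $\pi_1(M)$ is finite, the analogue of Militon's theorem would say that the fragmentation norm is bounded. This is known for spheres \cite{CF06, MR18}, and Rosendal lists the remaining manifolds with finite fundamental group as open \cite[Section~8]{Ro26}. For the projective plane the norm is unbounded, as a consequence of work of B\"oke \cite{Bo26}. In view of this and of Theorem~\ref{thm:main}, one might expect the same for $\RR\mathrm P^3$. Our second main theorem shows otherwise.

\begin{thm}[Boundedness for lens spaces]\label{thm:lensintro}
For every lens space $L = L(p,q)$ with $p \geq 1$, the fragmentation norm on $\Homeo_0(L)$ is bounded.
\end{thm}

\subsection{Connecting isotopic surfaces}

The lower bound in Theorem~\ref{thm:main} comes from the complex $\Sd(M,\phi)$ of Herrmann and Quintanilha \cite{HQ20}. Its vertices are the oriented hypersurfaces representing a homology class~$\phi$, not taken up to isotopy, and its edges record disjointness. They proved that it is connected. For irreducible and boundary-irreducible $3$-manifolds, they proved the same for the subcomplex $\Td(M,\phi)$ of Thurston norm-realizing surfaces.

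They also asked whether isotopic hypersurfaces can be joined by a path inside their isotopy class \cite[Question~6.10]{HQ20}. Such a path exists by compactness, since a moving hypersurface stays disjoint from a fixed parallel copy of itself for a short time. This argument gives no control on the length of the path, and we show that the distance in $\Sd(M,\phi)$ gives none either. Write $d^\dagger$ for that distance, and $d_x$ for the distance through surfaces whose Thurston complexity~$\chi_-$ is at most~$x$.

\begin{thm}[Long sequences of disjoint surfaces]\label{thm:long}
Let $M$ be a closed connected oriented $3$-manifold, let $S \subset M$ be an oriented surface representing a non-zero class, and let $x \geq \chi_-(S)$. Then there are a smooth flow $(g_s)$ on~$M$ and a constant~$C$ such that, for all $s\in\RR$,
\[ d^\dagger(S, g_sS) \le C \qquad\text{and}\qquad d_x(S, g_sS) \geq |s| - C. \]
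\end{thm}

In particular, neither the isotopy class of~$S$ nor $\Td(M,\phi)$ is coarsely embedded in $\Sd(M,\phi)$.

The flow is a twist along a null-homotopic knot~$W$ that meets every vertex of complexity at most~$x$. Given a path of such vertices, we compress all of them in the complement of~$W$, keeping consecutive ones disjoint. Each compressed surface then marks a point on the universal cover of~$W$. Disjoint surfaces mark points less than one turn apart, whereas the flow carries the marked point along~$W$ at unit speed.

\subsection{Related work}

Twists along loops of infinite order in $\pi_1(M)$ were used by Calegari and Freedman to produce undistorted elements \cite[Example~6.8]{CF06}, and by Mann and Rosendal to embed $C([0,1])$ in $\Homeo_0(M)$ \cite{MR18}. The formula for~$f_u$ is theirs. Their lower bounds come from displacement, and so give nothing for null-homotopic loops.

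The idea of estimating distance in a complex of actual submanifolds by removing an invariant set is due to Bowden, Hensel and Webb \cite{BHW22}, who puncture a surface at finitely many points. Our knot plays the part of their punctures, and Proposition~\ref{prop.tighten} is a $3$-dimensional counterpart of one of their comparison inequalities. Spinning a surface around a torus is a classical way to produce infinitely many Seifert surfaces \cite{Ei77}, and distance in complexes of Seifert surfaces was measured through covering spaces by Kakimizu \cite{Ka92}.

The norm $\|\cdot\|$ should not be confused with the conjugation-invariant fragmentation norm, in which arbitrary balls are allowed. Burago, Ivanov and Polterovich proved that all conjugation-invariant norms on $\Diff_0(M)$ are bounded when $M$ is a closed $3$-manifold \cite{BIP08}. We use their theorem to reduce Theorem~\ref{thm:lensintro} to a statement about arcs. The arcs are then braided by Alexander's method \cite{Al23}, in a form close to the one used for grid diagrams in lens spaces \cite{BG09}.

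\subsection{Additional results}

In the $3$-torus we determine exactly which contractible knots obstruct distortion. A smooth flow having such a knot as a periodic orbit is always undistorted, unless the knot lies in a ball (Corollary~\ref{cor.torus}). We also show that an undistorted element can become bounded when it is lifted to a finite cover (Corollary~\ref{cor.cover}). Finally, Theorem~\ref{thm:lensintro} implies that every isometric action of the abstract group $\Homeo_0(L)$ has bounded orbits (Corollary~\ref{cor.strong}).

Our methods do not decide the case of a finite non-cyclic fundamental group, which we leave as Question~\ref{quest}.

\subsection{Outline of the article}

Section~\ref{sec.prelim} collects what we need about the fragmentation norm and relates it to $\Sd(M,\phi)$. In Section~\ref{sec.tight} we compress paths of surfaces in a knot complement, and in Section~\ref{sec.rotation} we prove the distance estimate at the core of the paper, Theorem~\ref{thm.rotation}. Theorems~\ref{thm:main} and~\ref{thm:long} are deduced in Section~\ref{sec.twists}. Section~\ref{sec.lens}, which depends only on Section~\ref{sec.prelim}, contains the proof of Theorem~\ref{thm:lensintro}. The applications are in Section~\ref{sec.apps}.

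\section{A note on the fragmentation norm}\label{sec.prelim}

Throughout, $M$ is a closed connected smooth $3$-manifold with a Riemannian metric. From now on, a \textbf{ball} is a smoothly embedded closed $3$-ball.

A homeomorphism is \textbf{$\varepsilon$-small} if it moves every point by less than~$\varepsilon$. For sufficiently small~$\varepsilon$, such homeomorphisms lie in $\Homeo_0(M)$ by local contractibility \cite{EK71}, and they generate it.

\begin{thm}[Mann--Rosendal {\cite[Section~2]{MR18}}]\label{thm.MR}
For all sufficiently small $\varepsilon>0$, word length with respect to the $\varepsilon$-small homeomorphisms is bi-Lipschitz equivalent to the fragmentation norm. It is bounded on the set of homeomorphisms supported in any given ball.
\end{thm}

We fix such an~$\varepsilon$, say \textbf{small} for $\varepsilon$-small, and let $\|\cdot\|$ denote this word length. We may decrease~$\varepsilon$ whenever convenient. A subset of $\Homeo_0(M)$ is \textbf{bounded} if $\|\cdot\|$ is bounded on it. Subdividing the time interval shows that
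\begin{equation}\label{eq.speed}
\|g_1\| \le v/\varepsilon + 1
\end{equation}
for every isotopy $(g_s)_{s\in[0,1]}$ from the identity that moves points at speed at most~$v$.

For a compact orientable surface~$S$, let $\chi_-(S)$ be the sum of $\max\{0,-\chi\}$ over its components.

\begin{dfn}
Suppose $M$ is oriented and $\phi \in \h_2(M)$ is non-zero. The vertices of $\Sd(M,\phi)$ are the closed oriented smooth surfaces in~$M$, possibly disconnected, that represent~$\phi$. Its simplices are the finite sets of pairwise disjoint vertices. For $x \geq 0$, we let $\Sd_x(M,\phi)$ be the full subcomplex on the vertices with $\chi_- \le x$.

A \textbf{path of length~$m$} is a sequence $T_0,\dots,T_m$ of vertices in which consecutive terms are disjoint. The resulting distances on the two complexes are denoted by $d^\dagger$ and~$d_x$.
\end{dfn}

The distance $d^\dagger$ is finite by \cite[Theorem~1.1]{HQ20}. We allow $d_x$ to be infinite.

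\begin{lem}[Distance bounds the norm]\label{lem.orbit}
For each vertex $S$ of $\Sd_x(M,\phi)$ there is a constant~$C$ such that $d_x(S,gS) \le C\|g\|$ for all diffeomorphisms $g \in \Homeo_0(M)$.
\end{lem}

\begin{proof}
Let $S'$ be a disjoint parallel copy of~$S$, and take $\varepsilon$ less than the distance between them in~$M$. Write $g = s_1\cdots s_m$ with all $s_i$ small. Homeomorphisms of a $3$-manifold can be uniformly approximated by diffeomorphisms \cite{Mu60}. Approximating $s_1,\dots,s_{m-1}$ and solving for~$s_m$, we may assume that all $s_i$ are small diffeomorphisms. Put $g_i = s_1\cdots s_i$. Then $g_iS'$ is disjoint from both $g_iS$ and $g_{i+1}S$, and all these surfaces are vertices of $\Sd_x(M,\phi)$. Hence $d_x(S,gS) \le 2m$.
\end{proof}

\section{Paths of surfaces can be tightened}\label{sec.tight}

In this section and the next, $M$ is oriented, $\phi\in\h_2(M)$ is non-zero, and $\Sd_x(M,\phi)$ is non-empty. The words ``vertex'' and ``path'' refer to this complex. We write $\phi\cdot W$ for the algebraic intersection number of~$\phi$ with an oriented knot~$W$.

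\begin{dfn}
A smooth knot $W \subset M$ is \textbf{blocking} for $(\phi,x)$ if
\begin{itemize}
\item $\phi\cdot W = 0$,
\item the exterior of~$W$ is irreducible, and
\item $W$ meets every vertex of $\Sd_x(M,\phi)$.
\end{itemize}
\end{dfn}

Blocking knots will be constructed in Lemma~\ref{lem.exist}. For now we fix one, together with an identification $W = \RR/\ZZ$.

As a model for the exterior we use the compact manifold~$X$ obtained from~$M$ by replacing each point of~$W$ with its circle of normal directions. Diffeomorphisms of~$M$ that preserve~$W$ act on~$X$. A surface~$T$ transverse to~$W$ gives a properly embedded surface $T^\circ \subset X$, whose boundary consists of the circles over $T\cap W$.

The torus $\bd X$ is incompressible. Otherwise the irreducible manifold~$X$ would be a solid torus, and $\h_1(M)$ would be generated by loops in $\bd X$. All such loops have zero intersection number with~$\phi$, which contradicts $\phi\neq0$.

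A \textbf{surgery disc} for~$T$ is a disc~$D$ in the interior of~$X$ with $D \cap T = \bd D$, meeting $T$ transversely. It is a \textbf{compressing disc} if $\bd D$ bounds no disc in~$T^\circ$. To \textbf{surger} $T$ along~$D$, we replace a thin annulus around $\bd D$ by two copies of~$D$, one on each side, and discard all sphere components of the result that miss~$W$. Such spheres bound balls in~$X$. Surgery therefore preserves the homology class, and since it does not increase~$\chi_-$, it takes vertices to vertices.

Surgery along a compressing disc strictly decreases the non-negative integer
\[ \kappa(T) := \sum_{F \text{ component of } T^\circ} (2-\chi(F))^2, \]
and surgery along any other disc leaves it unchanged.

\begin{dfn}
A vertex $T$ is \textbf{tight} if it is transverse to~$W$, has no compressing disc, and $T^\circ$ has no sphere components.
\end{dfn}

The result of a surgery can be pushed off the original surface. So every vertex is at finite $d_x$-distance from a tight one. The point of the next statement is that a whole path can be made tight with no increase in length.

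\begin{prop}[Tightening a path]\label{prop.tighten}
Let $S$ and $S'$ be tight vertices joined by a path of length~$m$. Then there is a path $T_0,\dots,T_m$ of tight vertices such that $T_0$ and $T_m$ are obtained from $S$ and $S'$, respectively, by isotopies supported in $M\setminus W$.
\end{prop}

\begin{proof}
Call a path $T_0,\dots,T_m$ \emph{admissible} if its endpoints are as in the statement, all its terms are transverse to~$W$, and no $T_i^\circ$ has a sphere component. We get one from the given path by perturbing the interior terms and discarding spheres. Call an admissible path \emph{minimal} if it minimizes $\sum_i\kappa(T_i)$. We show that the terms of a minimal path have no compressing discs.

Suppose that some $T_j$ has a compressing disc~$D$. After small isotopies of the other terms, we may assume that they are transverse to $D$ and to~$\bd D$. Each $T_i \cap D$ then consists of circles and arcs, and $T_j\cap D = \bd D$. Among all minimal paths with such a disc, choose one for which the total number of circles, summed over all~$i$, is least.

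Circles belonging to different terms may cross. Pick a circle~$\gamma$ bounding a subdisc $D' \subseteq D$ of least area, and let $T_i$ be the term it belongs to. The surfaces $T_{i-1}$ and $T_{i+1}$ miss~$\gamma$, and so do the other components of $T_i \cap D$. If any of these met~$D'$, it would do so in a circle bounding a smaller disc. Hence $D'$ is a surgery disc for~$T_i$ that is disjoint from the neighbors of~$T_i$. Surgering $T_i$ along~$D'$ produces another path of length~$m$.

If $D'$ is a compressing disc, then $0<i<m$, because the endpoints are tight. The new path is admissible and has a smaller value of $\sum_i\kappa(T_i)$, a contradiction.

Otherwise $\gamma$ bounds a disc $E \subset T_i^\circ$, and in particular $i \neq j$. The surgery replaces $E$ by a parallel copy of~$D'$. We check that the new path is admissible also when $i\in\{0,m\}$. In that case the sphere $E \cup D'$ bounds a ball in~$X$. Its interior misses~$T_i$, since a component of~$T_i$ contained in a ball would be compressible or a sphere. So the surgery amounts to an isotopy across this ball. In all cases, then, the new path is minimal and $D$ is still a compressing disc for~$T_j$. But $\gamma$ has disappeared and no circle has been created, again a contradiction.
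\end{proof}

\section{Rotation bounds distance}\label{sec.rotation}

Let $(g_s)_{s\in[0,1]}$ be a smooth isotopy of~$M$ from the identity such that each $g_s$ preserves~$W$. Its restriction to $W = \RR/\ZZ$ lifts uniquely to an isotopy $(\bar g_s)$ of~$\RR$ from the identity.

\begin{thm}[Rotation bounds distance]\label{thm.rotation}
Let $W$ be blocking for $(\phi,x)$, let $S$ be a tight vertex, and let $(g_s)$ be as above. Then
\[ d_x(S, g_1S) \;\geq\; \min_{t\in\RR}\, |\bar g_1(t) - t|. \]
\end{thm}

The proof consists in assigning a real number to each tight vertex. Let $\tilde X$ be the universal cover of~$X$. Its boundary components are planes, and we fix one of them,~$\Pi$. The projection $\bd X \to W$ lifts to a map $t\colon \Pi\to\RR$ whose fibers are lines.

Let $T$ be a tight vertex. All components of $T^\circ$ are incompressible, and none is a disc. We call a component \textbf{essential} if it has non-empty boundary and is not a boundary-parallel annulus. A \textbf{wall} of~$T$ is a component of the pre-image in~$\tilde X$ of an essential component, provided it meets~$\Pi$.

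\begin{lem}[Walls]\label{lem.walls}
Each wall $A$ of a tight vertex~$T$ meets~$\Pi$ in a single line $\{t = a\}$. The set of numbers~$a$ arising in this way is non-empty, discrete, and invariant under integer translations.
\end{lem}

\begin{proof}
Let $F \subseteq T^\circ$ be the essential component covered by~$A$. In an irreducible manifold with torus boundary, a connected two-sided incompressible surface is boundary-incompressible unless it is a boundary-parallel annulus \cite[Section~1.2]{Ha07}. Hence the double of~$F$ is incompressible in the double of~$X$, and it is $\pi_1$-injective by the Loop Theorem.

Suppose $A\cap\Pi$ contained two lines. A path in~$A$ between them projects to a path that is homotopic rel endpoints into~$\bd X$ within~$X$, but not into~$\bd F$ within~$F$. Its double is a loop contradicting $\pi_1$-injectivity.

A boundary-parallel annulus in $T^\circ$ comes from a null-homologous sphere in~$T$. If there were no essential component, discarding these spheres would leave a vertex disjoint from~$W$, which is impossible as $W$ is blocking. The set in the statement is thus the pre-image in~$\RR$ of a non-empty finite subset of~$W$.
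\end{proof}

We call $a$ the \textbf{level} of~$A$. Since $\tilde X$ is simply connected, $\tilde X \setminus A$ has two components. Let $A^+$ be the one containing the half-plane $\{t>a\}$ of~$\Pi$, and $A^-$ the other one.

\begin{lem}[A distant boundary plane]\label{lem.plane}
For each tight vertex~$S$, some boundary plane~$\Pi'$ of~$\tilde X$ meets no wall of~$S$.
\end{lem}

\begin{proof}
Intersection with~$\phi$ is a non-zero homomorphism $\pi_1(X)\to\ZZ$. Let $\hat X$ be the corresponding infinite cyclic cover. The homomorphism vanishes on loops in~$\bd X$, because $\phi\cdot W = 0$, and on loops in~$S^\circ$, because $S$ is two-sided. So $\Pi$ projects to a torus in~$\hat X$, and the walls of~$S$ project to finitely many compact surfaces meeting that torus. A distant translate of the torus misses these surfaces, and we let $\Pi'$ be any plane above it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.rotation}]
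Take $\Pi'$ as in Lemma~\ref{lem.plane} and fix a point $o\in\Pi'$. For a tight vertex~$T$, define
\[ \rho(T) := \max\{\text{level of } A \mid \text{$A$ is a wall of $T$ with $o \in A^+$}\}. \]
To see that the maximum exists, join $o$ to~$\Pi$ by a compact path. It meets only finitely many walls, and its two ends lie on the same side of every other wall. So $o\in A^+$ for all walls of sufficiently low level, and $o\in A^-$ for all walls of sufficiently high level. We establish three properties of~$\rho$.

\begin{enumerate}
\item \emph{Isotopies supported in $M\setminus W$ do not change~$\rho$.} Indeed, they lift to isotopies of~$\tilde X$ that fix $\Pi$ and~$o$ pointwise.

\item \emph{If $T$ and $T'$ are disjoint tight vertices, then $|\rho(T)-\rho(T')|<1$.} Let $A$ be the wall of~$T$ at level $a = \rho(T)$. No level of~$T'$ is congruent to~$a$ modulo~$1$, so by Lemma~\ref{lem.walls} there is a wall~$B$ of~$T'$ with level $b \in (a-1,a)$. It is connected, misses~$A$ and meets~$A^-$, so it lies in~$A^-$. The connected set~$A^+$ therefore misses~$B$. As it meets~$B^+$, we get $o\in A^+\subseteq B^+$. Hence $\rho(T') \geq b > \rho(T)-1$, and the other inequality follows by symmetry.

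\item \emph{The vertex $g_1S$ is tight, and $\rho(g_1S) = \bar g_1(\rho(S))$.} Tightness is clear. The isotopy lifts to an isotopy $(\tilde g_s)$ of~$\tilde X$ from the identity. This preserves each boundary plane and satisfies $t\circ\tilde g_s = \bar g_s\circ t$ on~$\Pi$. So $\tilde g_1$ takes the wall~$A$ of~$S$ at level~$a$ to the wall of $g_1S$ at level $\bar g_1(a)$, respecting sides. The plane~$\Pi'$ lies entirely on one side of~$A$ and contains both $o$ and $\tilde g_1^{-1}(o)$. Thus $o\in\tilde g_1(A^+)$ if and only if $o\in A^+$, and the formula follows because $\bar g_1$ is increasing.
\end{enumerate}

Now suppose $S$ and $g_1S$ are joined by a path of length~$m$, and let $T_0,\dots,T_m$ be given by Proposition~\ref{prop.tighten}. The three properties yield
\[ m \;\geq\; |\rho(T_m)-\rho(T_0)| \;=\; |\rho(g_1S)-\rho(S)| \;=\; |\bar g_1(\rho(S))-\rho(S)|. \qedhere\]
\end{proof}

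\section{Undistorted twists}\label{sec.twists}

To apply Theorem~\ref{thm.rotation}, we need a blocking knot that is invisible to the fundamental group.

\begin{lem}[Null-homotopic blocking knots]\label{lem.exist}
Let $M$ be oriented, let $\phi\in\h_2(M)$ be non-zero, and let $x\geq0$. Then some null-homotopic knot is blocking for $(\phi,x)$.
\end{lem}

\begin{proof}
By a theorem of Myers, every loop in~$M$ is homotopic to a knot whose exterior is irreducible and has incompressible boundary \cite[Theorem~1.1]{My93}. Choose such a knot~$K$ with $n := \phi\cdot K > x$, and let $V$ be a tubular neighborhood of it. Let $W\subset V$ be a Whitehead double of~$K$. It is null-homotopic in~$V$, and its exterior~$Z$ in~$V$ is the exterior of the Whitehead link, which is hyperbolic. The exterior~$X$ of~$W$ in~$M$ is a union of two irreducible manifolds along the incompressible torus~$\bd V$, so it is irreducible.

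Suppose a vertex~$T$ of $\Sd_x(M,\phi)$ misses~$W$. After surgeries, $T$ is incompressible in~$X$ and has no sphere components. After an isotopy in~$X$, it meets $\bd V$ in curves that are essential in~$T$. These curves cut~$T$ into pieces of non-positive Euler characteristic, so $\chi_-(T) \geq \chi_-(T\cap Z)$.

The surface $T \cap Z$ is dual to the restriction to~$Z$ of the Poincar\'e dual of~$\phi$. This restriction factors through $\h^1(V)\cong\ZZ$, and it is $n$~times a non-zero integral class. The Thurston norm is homogeneous, and on the hyperbolic manifold~$Z$ it is at least~$1$ on non-zero integral classes \cite{Th86}. Hence $\chi_-(T)\geq n>x$, a contradiction.
\end{proof}

\begin{prop}[Twists move tight vertices far]\label{prop.twist}
Let $W$ be blocking for $(\phi,x)$ and let $S$ be a tight vertex. Let $N = \RR/\ZZ\times\DD^2$ be a tubular neighborhood of~$W$ that meets~$S$ in discs of the form $\{t\}\times\DD^2$. If a smooth isotopy $(g_s)_{s\in[0,1]}$ from the identity agrees on~$N$ with $(f_{su})$, then
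\[ d_x(S,g_1S)\geq\|u\|_\infty. \]
\end{prop}

\begin{proof}
Let $z$ be an interior point of~$\DD^2$ and put $W_z = \RR/\ZZ\times\{z\}$. A compactly supported isotopy of the open disc taking $0$ to~$z$ gives an isotopy of~$M$ that preserves~$S$ and takes $W$ to~$W_z$. So $W_z$ is blocking, and $S$ is tight with respect to it. Theorem~\ref{thm.rotation}, applied to~$W_z$, gives $d_x(S,g_1S)\geq|u(z)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Put $\phi = [S]$. Let $W$ be blocking for $(\phi,x)$, and let $S_0$ be a tight vertex at finite $d_x$-distance from~$S$. Choose $N$ as in Proposition~\ref{prop.twist} for~$S_0$. Let $u$ be smooth, supported in the interior of~$\DD^2$, with $\|u\|_\infty=1$, and put $g_s = f_{su}$. Then
\[ d_x(S,g_sS)\geq |s| - 2\,d_x(S,S_0). \]
Since $\phi\cdot W=0$, the class~$\phi$ comes from $\h_2(M\setminus N)$, so it is represented by a closed surface~$F$ disjoint from~$N$. The flow fixes~$F$, and therefore $d^\dagger(S,g_sS)\le 2\,d^\dagger(S,F)<\infty$.
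\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound holds for every smooth solid torus, by~\eqref{eq.speed}. Since $u\mapsto f_u$ is a homomorphism, it also allows us to assume, in proving the lower bound, that $u$ is smooth and supported in the interior of~$\DD^2$.

As $\pi_1(M)$ is infinite, there is a connected oriented finite cover $M'\to M$ with positive first Betti number. This is a consequence of geometrization and Agol's theorem \cite{Ag13}; see \cite{AFW15}. Choose $\phi\in\h_2(M')$ non-zero and $x$ such that $\Sd_x(M',\phi)$ is non-empty.

Lemma~\ref{lem.exist} provides a null-homotopic blocking knot $W\subset M'$. By general position, we may assume that the covering map embeds~$W$ in~$M$. Let $S$ be a tight vertex, and let $N'$ be a neighborhood of~$W$ as in Proposition~\ref{prop.twist}, so thin that it embeds as well. We take $N\subset M$ to be its image.

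Lift the isotopy $(f_{su})_{s\in[0,1]}$ to an isotopy of~$M'$ from the identity, ending at~$f'_u$. On~$N'$ it is given by the same formula as on~$N$. Proposition~\ref{prop.twist} and Lemma~\ref{lem.orbit} give
\[ \|u\|_\infty \le d_x(S,f'_uS)\le C\|f'_u\|, \]
with $C$ independent of~$u$.

It remains to compare $\|f'_u\|$ with $\|f_u\|$. Give $M'$ the lifted metric, and use the same~$\varepsilon$ on both manifolds, less than the injectivity radius of~$M$. Every small homeomorphism of~$M$ then has a small lift. So $f_u'$ is a product of $\|f_u\|$ small homeomorphisms and one deck transformation, which necessarily lies in $\Homeo_0(M')$. There are finitely many deck transformations, so $\|f'_u\|\le\|f_u\|+C'$ for a constant~$C'$.
\end{proof}

\section{The group of a lens space is bounded}\label{sec.lens}

We turn to Theorem~\ref{thm:lensintro}. By an \textbf{arc system} we mean a finite union of disjoint smooth compact arcs. The first step applies to any closed connected $3$-manifold.

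\begin{prop}[Reduction to arcs]\label{prop.arcs}
Suppose there are a ball $B\subset M$ and a bounded set $\mathcal B\subset\Homeo_0(M)$ such that every arc system is moved into the interior of~$B$ by some element of~$\mathcal B$. Then $\Homeo_0(M)$ is bounded.
\end{prop}

\begin{proof}
Call a diffeomorphism a \emph{slide} if it is compactly supported in some smooth chart $\RR^2\times\RR$, where it has the form $(y,t)\mapsto(y,v(y,t))$. Slides form a symmetric conjugation-invariant subset of $\Diff_0(M)$. This group is simple \cite{Th74}, so they generate it. Word length in slides is then a conjugation-invariant norm, and it is bounded by the theorem of Burago, Ivanov and Polterovich \cite{BIP08}. Moreover, $\Diff_0(M)$ is dense in $\Homeo_0(M)$: diffeomorphisms are dense \cite{Mu60}, and in dimension~$3$ topologically isotopic diffeomorphisms are smoothly isotopic \cite{Ce68, Ha83}. It thus suffices to show that the set of slides is bounded.

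Let $s$ be a slide supported in $E\times J$, where $E$ is a compact square and $J$ a compact interval. For $\eta>0$ and $i\in\{0,1,2\}$, let $O_i\subset\RR^2$ be the set of points with no coordinate in $\eta(\ZZ+i/3)$. Each $O_i$ is a disjoint union of open squares of side~$\eta$, and the three sets cover~$\RR^2$. Let $\lambda_0,\lambda_1,\lambda_2$ be a subordinate partition of unity. For $\lambda\colon\RR^2\to[0,1]$, put
\[ s_\lambda(y,t) = \big(y,\ (1-\lambda(y))\,t+\lambda(y)\,v(y,t)\big). \]
Then $s = (s\,s_{\lambda_0+\lambda_1}^{-1})(s_{\lambda_0+\lambda_1}s_{\lambda_0}^{-1})\,s_{\lambda_0}$, and each of the three factors has compact support in one of the sets $(O_i\cap E)\times J$.

Let $\sigma$ be one of these factors. The segments $\{y\}\times J$, where $y$ is the center of a square of~$O_i$ meeting~$E$, form an arc system~$A$. Choose $b\in\mathcal B$ moving~$A$ into the interior of~$B$, so that $b^{-1}(B)$ is a neighborhood of~$A$. Contracting these squares towards their centers, and tapering off just beyond the ends of~$J$, gives a homeomorphism~$k$ that carries the support of~$\sigma$ into $b^{-1}(B)$. It keeps each point in its own horizontal square. So $k$ is small, however strong the contraction, if $\eta$ was chosen small enough for the given chart. Now $(bk)\sigma(bk)^{-1}$ is supported in~$B$, and Theorem~\ref{thm.MR} bounds $\|\sigma\|$ independently of~$s$.
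\end{proof}

For the rest of the section, let $L$ be the quotient of $\Sph^3\subset\CC^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^qz_2)$, where $\zeta = e^{2\pi i/p}$ and $q$ is coprime to~$p$. Define $r\in[0,\pi/2]$ by $|z_1|=\cos r$. The circles $c=\{r=0\}$ and $c'=\{r=\pi/2\}$ are the cores of the Heegaard splitting, and their complement is $\Sigma\times(0,\pi/2)$ for a torus~$\Sigma$. The maps
\[ \theta = \tfrac{p}{2\pi}\arg z_1\colon L\setminus c'\to\RR/\ZZ, \qquad \theta' = \tfrac{p}{2\pi}\arg z_2\colon L\setminus c\to\RR/\ZZ \]
are trivial bundles whose fibers are open discs, and $(\theta,\theta',r)$ are local coordinates on $\Sigma\times(0,\pi/2)$. Each fiber of~$\theta'$ has its center on~$c'$. Up to scale, $\theta$ is an angular coordinate on it, and it increases by~$p$ in one turn around the center.

\begin{lem}[Fiberwise homeomorphisms are bounded]\label{lem.fiberwise}
There is $\delta>0$ such that the homeomorphisms with compact support in $L\setminus c'$ that change~$\theta$ by less than~$\delta$ form a bounded subset of $\Homeo_0(L)$. The same holds with $c$ and~$\theta'$ in place of $c'$ and~$\theta$.
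\end{lem}

\begin{proof}
A homeomorphism of $[0,\pi/2]$ that is the identity near both ends acts on~$L$ through the coordinate~$r$, preserving $\theta$ and~$\theta'$. By linear interpolation and~\eqref{eq.speed}, these homeomorphisms of~$L$ form a bounded set. Conjugating by one of them moves any compact support in $L\setminus c'$ into $\{r<\delta\}$. For suitable~$\delta$, a homeomorphism supported there that changes~$\theta$ by less than~$\delta$ is small. The second statement is symmetric.
\end{proof}

Identify $L\setminus c'$ with $\RR/\ZZ\times\RR^2$, so that $\theta$ is the first coordinate. A \textbf{coil with $m$ turns}, for a positive integer~$m$, is an embedded arc of the form $t\mapsto(t,z(t))$, where $z\colon[0,m]\to\RR^2$ is continuous.

\begin{lem}[Braiding at bounded cost]\label{lem.braid}
There is a bounded subset of $\Homeo_0(L)$ such that every arc system is moved into a coil by one of its elements.
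\end{lem}

\begin{proof}
Orient the arc system~$A$. We modify it in four steps, each of which uses a fixed number of homeomorphisms that are either small or as in Lemma~\ref{lem.fiberwise}.

\emph{Step 1.} Perturb $A$ so that it lies in $\Sigma\times(0,\pi/2)$ and its projection to~$\Sigma$ is a generic immersion. The two tangent vectors at a double point lie in a common open half-plane. Rotating a tiny disc around each double point, and with it the column above that disc, we arrange that $\theta$ increases along both branches. Tapered off near $c$ and~$c'$, this is a small homeomorphism.

Another small homeomorphism makes $A$ polygonal in the coordinates $(\theta,\theta',r)$, still with generic projection. Call an edge \emph{rising} if $\theta$ strictly increases along it, and \emph{level} if $\theta'$ is constant on it. We may assume that all edges through double points are rising and that the vertices have distinct values of~$\theta'$.

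\emph{Step 2.} At each interior vertex where $\theta'$ has a local extremum, cut the corner by a tiny level edge. Now let $e$ be an edge that is neither rising nor level. Thicken its projection slightly in the $\theta$-direction, to a parallelogram. There is no double point on~$e$, and each adjacent edge is level or continues beyond the $\theta'$-range of~$e$. So we can make these parallelograms so thin that their interiors miss each other and the rest of the projection.

Cut each parallelogram into very short pieces along levels of~$\theta'$. Over each piece, replace the segment of~$e$ by a tooth with the same endpoints, consisting of a rising edge, a level edge and another rising edge. These replacements are supported in tiny boxes with disjoint interiors, so together they form a small homeomorphism. Every edge is now either rising, or a short level edge without double points. We choose the level edges to lie in distinct fibers of~$\theta'$.

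\emph{Step 3.} Let $J$ be a level edge along which $\theta$ decreases, and let $\Delta$ be the fiber of~$\theta'$ containing it. As $J$ has no double points, the sector of~$\Delta$ between~$J$ and the center meets~$A$ only in~$J$. The same is true of the disc $E\subset\Delta$ formed by this sector and a tiny round disc about the center. Push $J$ across~$E$. The new arc runs radially towards the center, around the center in the direction of increasing~$\theta$, and radially back.

The discs $E$ lie in distinct fibers, and each push is supported in an arbitrarily small neighborhood of its disc. All pushes together are therefore realized by a single homeomorphism with compact support in $L\setminus c$ that changes~$\theta'$ by less than~$\delta$.

\emph{Step 4.} The arcs are again polygonal in $\Sigma\times(0,\pi/2)$, and $\theta$ is non-decreasing along them. A slight perturbation of the vertices, which is realized by a small homeomorphism, makes all edges rising.

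Finally, join the end of each arc to the start of the next by a rising polygonal path, and prolong the result at both ends until $\theta=0$. In general position this gives a coil containing the arcs.
\end{proof}

A closed braid can be knotted in many ways. A coil has free ends, and all of its braiding can be combed off one end without changing~$\theta$. By Lemma~\ref{lem.fiberwise}, the cost of doing so does not depend on the coil.

\begin{lem}[Combing a coil]\label{lem.comb}
Any two coils with $m$ turns differ by a homeomorphism with compact support in $L\setminus c'$ that preserves~$\theta$.
\end{lem}

\begin{proof}
Let $H$ be the group of such homeomorphisms, and let the coils be given by $z$ and~$z'$. After applying an element of~$H$, we have $z(0)=z'(0)$. Suppose $z=z'$ on $[0,a]$, for some $a<m$ in $\frac12\ZZ$. Let $P$ be the common initial arc and put $b=a+\frac12$. By induction, it suffices to make $z$ and~$z'$ agree on $[a,b]$ using an element of~$H$ that fixes~$P$ pointwise.

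Let $\Omega$ be the space of paths $y\colon[a,b]\to\RR^2$ with $y(a)=z(a)$ and $y(t)\neq z(t-j)$ for all integers $1\le j\le t$, with the uniform topology. It contains the restrictions of $z$ and~$z'$, and the pointwise stabilizer of~$P$ in~$H$ acts on it. We show that $\Omega$ is connected and that the orbits are open.

A continuous family of homeomorphisms of~$\RR^2$, indexed by $t\in[a,b]$, makes the strands $z(t-j)$ with $1\le j\le a$ constant. This identifies $\Omega$ with the space of paths in a finitely punctured plane~$Y$ that start at a given point and whose endpoint avoids at most one further point. (That point comes from $z(0)$, when $b$ is an integer.) Taking the endpoint of the lifted path gives a fibration of~$\Omega$ with connected fibers. Its base is the complement of a discrete closed set in the universal cover of~$Y$. Hence $\Omega$ is connected.

Now let $y\in\Omega$, extended as a constant beyond~$b$. Choose $\eta<\frac12$ so that $|y(t)-z(t-j)|>\eta$ for all $t\in[a,b+\eta]$ and $1\le j\le t$. Let $\beta\colon[a,b+\eta]\to[0,1]$ be continuous, equal to~$1$ on $[a,b]$ and to~$0$ at $b+\eta$. If $y'\in\Omega$ satisfies $\sup|y'-y|<\eta$, extend it in the same way and put
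\[ (t,w)\mapsto\Big(t,\ w+\beta(t)\max\big\{0,\,1-|w-y(t)|/\eta\big\}\big(y'(t)-y(t)\big)\Big) \]
for $t\in[a,b+\eta]$. In each fiber this differs from the identity by a map with Lipschitz constant less than~$1$, so it is a homeomorphism. It is the identity for $t=a$ and for $t=b+\eta$. It thus extends to an element of~$H$, which fixes~$P$ and takes $y$ to~$y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lensintro}]
Let $\Delta_0$ be the compact disc $\{\theta'=0,\ r\geq\pi/4\}$, and let $B$ be a ball containing it in its interior. A spiral in~$\Delta_0$ around the center, along which both $r$ and~$\theta$ strictly increase, is embedded. So $\Delta_0$ contains a coil with $m$ turns for every~$m$.

Given an arc system, move it into a coil by Lemma~\ref{lem.braid}, and move that coil into~$\Delta_0$ by Lemma~\ref{lem.comb}. The second homeomorphism belongs to a fixed bounded set by Lemma~\ref{lem.fiberwise}. The hypothesis of Proposition~\ref{prop.arcs} is satisfied, and the theorem follows.
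\end{proof}

\section{Applications}\label{sec.apps}

Theorem~\ref{thm.rotation} puts no condition on the isotopy away from the knot. A single periodic orbit can therefore prevent a flow from being distorted. In the $3$-torus this gives a sharp statement.

\begin{cor}[Periodic orbits in the $3$-torus]\label{cor.torus}
For a null-homotopic knot $W\subset\TT^3$, the following are equivalent:
\begin{enumerate}
\item $W$ is not contained in a ball;
\item every smooth flow having $W$ as a periodic orbit has undistorted time-one map.
\end{enumerate}
\end{cor}

\begin{proof}
If $W$ lies in a ball, it is a periodic orbit of a flow supported in a slightly larger ball, and this flow is bounded by Theorem~\ref{thm.MR}.

Suppose $W$ does not lie in a ball, so that its exterior~$X$ is irreducible. Every class in $\h_2(\TT^3)$ is represented by tori. By Theorem~\ref{thm.rotation} and Lemma~\ref{lem.orbit}, it suffices to show that $W$ is blocking for $(\phi,0)$ for some $\phi\neq0$.

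If not, then $X$ contains tori $F_1,F_2,F_3$ whose classes in $\h_2(\TT^3)$ are linearly independent. They are incompressible in~$\TT^3$, hence in~$X$. No two of them can be made disjoint, because their intersection products are non-zero. By the JSJ decomposition, they can all be isotoped into the same Seifert fibered piece of~$X$. This piece has boundary, so the tori are isotopic to vertical ones \cite[Section~1.2]{Ha07}. A regular fiber is then homotopic to an essential curve in each~$F_i$. It gives a non-zero class in $\h_1(\TT^3)$ whose intersection number with all three~$F_i$ is zero, which is impossible.
\end{proof}

Displacement is essentially unchanged by lifting to a finite cover. The next corollary shows that the fragmentation norm of a $3$-manifold cannot be described by any quantity with this property.

\begin{cor}[Collapse in a finite cover]\label{cor.cover}
Suppose the universal cover of~$M$ is~$\RR^3$, and let $N$ be as in Theorem~\ref{thm:main}. Then there is a finite cover $M''\to M$ such that the lifts of the twists~$f_u$ form a bounded subset of $\Homeo_0(M'')$.
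\end{cor}

\begin{proof}
A lift of~$N$ to~$\RR^3$ lies in a ball. Since $\pi_1(M)$ is residually finite \cite{AFW15}, this ball embeds in some finite regular cover~$M''$, say of degree~$n$. Each of the $n$~components of the pre-image of~$N$ then lies in a ball. The lift of~$f_u$ supported in this pre-image is a product of $n$~homeomorphisms, one supported in each of these balls, and Theorem~\ref{thm.MR} applies. Any other lift differs from it by one of finitely many deck transformations.
\end{proof}

A group is \textbf{strongly distorted} if there are an integer~$n$ and a sequence $(w_j)$ with the following property: every sequence $(g_j)$ in the group lies in a subgroup with $n$~generators, in which $g_j$ has word length at most~$w_j$. Every element of such a group is distorted, and Cornulier showed that all its isometric actions have bounded orbits \cite[Appendix]{CF06}. The construction that Calegari and Freedman used for spheres \cite{CF06} now applies to lens spaces.

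\begin{cor}[Strong distortion]\label{cor.strong}
For every lens space~$L$, the group $\Homeo_0(L)$ is strongly distorted.
\end{cor}

\begin{proof}
Choose nested balls $B\subset B'\subset B''$ and homeomorphisms $a$ and~$b$ supported in $B'$ and~$B''$, respectively, with the following property: the balls $a^i(B)$, $i\geq0$, are pairwise disjoint and converge to a point, and so do the balls $b^j(B')$, $j\geq0$. Finitely many translates of the interior of~$B$ cover~$L$. By Theorem~\ref{thm:lensintro}, every element of $\Homeo_0(L)$ is a product of a bounded number of homeomorphisms supported in these translates. So it suffices to treat a sequence $(g_j)$ supported in~$B$. The infinite product
\[ k=\prod_{i,j\geq0} b^ja^i\,g_j\,a^{-i}b^{-j} \]
is a homeomorphism supported in~$B''$, and $g_j$ is the commutator of $b^{-j}kb^j$ and~$a$. Thus $g_j$ has length at most $4j+4$ in the generators $a,b,k$.
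\end{proof}

One class of closed $3$-manifolds is covered by neither of our main theorems.

\begin{quest}\label{quest}
Is $\Homeo_0(M)$ bounded when $M$ is a closed $3$-manifold whose fundamental group is finite and not cyclic, such as the Poincar\'e homology sphere?
\end{quest}

By Proposition~\ref{prop.arcs}, this is a question about moving arcs into a ball. The proof of Theorem~\ref{thm:lensintro} does not apply, because it uses a Heegaard splitting of genus one. The proof of Theorem~\ref{thm:main} does not apply either, because no cover of~$M$ contains a homologically non-trivial oriented surface.

\end{document}
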